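# Limit laws for the free energy and the endpoint of a directed polymer with long jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider directed polymers on $\mathbb Z^d$, $d\ge1$, whose step probabilities decay like $|x|^{-d-\alpha}(\log|x|)^{-b}$, where $\alpha>0$ and $b>4(d+\alpha)/d$. At every sufficiently low temperature, we prove that $\log Z_N-NF+b\log N$ converges in law to a random shift of the logarithm of a stable variable. We also prove that the endpoint distribution converges in law, without any averaging in $N$, and we describe the limit. This answers a question of Bates and Chatterjee for these walks. The results also hold at every temperature at which the nearest-neighbor polymer is localized, once an arbitrarily small tail of this form is added to its step law. No integrability is used.

## 1. Introduction

A directed polymer is a random walk reweighted by an i.i.d. space-time environment. At high temperature and in high dimension, its normalized partition function converges and the walk is diffusive. At low temperature the polymer localizes, and limit theorems are scarce.

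In the localized phase, the limit law of the free energy is known for integrable models in dimension $1+1$, such as the log-gamma polymer [7], and on trees [3, 11]. Other limit laws have been obtained by letting the temperature vary with the length or by taking heavy-tailed environments [1, 2]. For the endpoint distribution, Comets and Nguyen [9] proved convergence in law in the stationary log-gamma model. The general theory of Bates and Chatterjee [5] gives subsequential limits of Cesàro averages. They ask whether the endpoint distribution itself converges in law [5, Section 8, Problem 3]. Bates [4] extended their theory to arbitrary reference walks, including the long-range walks of Comets [8].

We determine both limit laws for a class of long-range walks, in every dimension and for a general unbounded environment. To our knowledge, neither has been published for a non-integrable polymer on $\mathbb Z^d$ with a light-tailed environment at a fixed temperature in the localized phase.

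### 1.1. The model and earlier results

Let $q$ be a probability on $\mathbb Z^d$. Let $(\omega_{t,x})_{t\ge1,x\in\mathbb Z^d}$ be i.i.d. under $\mathbb P$. We assume that

$$\lambda(t):=\log\mathbb E e^{t\omega_{1,0}}<\infty\ \text{ for all }t\in\mathbb R,\qquad \omega_{1,0}\text{ is unbounded above}.\tag{1.1}$$

Fix $\beta>0$ and put $\xi_{t,x}=e^{\beta\omega_{t,x}}$. A path $(S_m,\dots,S_n)$ with steps $X_t=S_t-S_{t-1}$ has weight $\prod_{t=m+1}^nq(X_t)\xi_{t,S_t}$. Let $Z_{m,n}(x,y)$ be the total weight of the paths from $(m,x)$ to $(n,y)$, and set
$$Z_n(y)=Z_{0,n}(0,y),\qquad Z_n=\sum_yZ_n(y),\qquad \mu_n(y)=Z_n(y)/Z_n.$$
We call $\mu_n$ the *endpoint distribution*. A superscript $r$ restricts a partition function to paths whose steps all have Euclidean norm at most $r$. The notation $Z_n[A]$ restricts it to a set $A$ of paths.

**Theorem 1.1** (Liu–Watbled [18], Bates [4, Section 2.1]). *The free energy $F=\lim n^{-1}\log Z_n\le\lambda(\beta)$ exists almost surely and in $L^1$, and it is deterministic. For some $c>0$ and all $n\ge1$, $x>0$,*
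$$\mathbb P(|\log Z_n-\mathbb E\log Z_n|>nx)\le2e^{-cn\min(x,x^2)}.$$

The case $F<\lambda(\beta)$ is called *very strong disorder*. For simple random walk in $d=1,2$, it holds at every $\beta>0$ [10, 17].

**Theorem 1.2** (Bates–Chatterjee [5], Bates [4, Theorem 1.2]). *In very strong disorder, for every $\delta>0$ there are $K<\infty$ and $\theta>0$ with the following property. Almost surely, the set of $n$ for which $\mu_n$ gives mass greater than $1-\delta$ to a set of diameter at most $K$ has lower density at least $\theta$.*

### 1.2. Main results

Fix $\alpha>0$ and put $p=d/(d+\alpha)$. We consider step laws with

$$q(x)\sim c_q|x|^{-d-\alpha}(\log|x|)^{-b}\quad(|x|\to\infty),\qquad c_q>0,\quad\kappa:=bp>4.\tag{1.2}$$

Throughout, we assume (1.1) and one of the following.

**(A)** The law $q$ satisfies (1.2), and $\beta$ is large enough, depending on $q$ and the law of $\omega$.

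**(B)** $q=(1-\eta)q_0+\eta q_1$. Here $q_0$ is finitely supported, the $q_0$-polymer is in very strong disorder at $\beta$, the probability $q_1$ satisfies (1.2), and $\eta>0$ is small enough, depending on these data.

Let $\Gamma_1<\Gamma_2<\cdots$ be the points of a unit-rate Poisson process on $(0,\infty)$. The sum $\Sigma=\sum_i\Gamma_i^{-1/p}$ is a one-sided $p$-stable variable.

**Theorem 1.3.** *The free energy is $F=\lim_n(pn)^{-1}\log\mathbb EZ_n^p$. There is a random variable $W\in(0,\infty)$, independent of $(\Gamma_i)$, such that*
$$\log Z_N-NF+b\log N\ \Longrightarrow\ \tfrac1p\log W+\log\Sigma .$$

For the endpoint, let $\mathcal Y$ be the space of probabilities on $\mathbb Z^d$ modulo translations, with metric $\inf_z\|\nu-\nu'(\cdot+z)\|$. Here and below, $\|\cdot\|$ is the $\ell^1$ norm. Since $\kappa>4$, we can fix $\gamma<1$ and define scales by

$$2\gamma(\kappa-1)>\kappa+2,\qquad r=e^{N^\gamma},\qquad\rho=\lceil r^2\rceil.\tag{1.3}$$

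Partition $\mathbb Z^d$ into the cubes $\Lambda_v=v+\{0,\dots,\rho-1\}^d$, $v\in\rho\mathbb Z^d$. Let $m^N_1\ge m^N_2\ge\cdots$ be their $\mu_N$-masses, and let $\nu_i^N$ be $\mu_N$ conditioned on the $i$-th cube in this order.

**Theorem 1.4.** *There is a probability $\Pi$ on $\mathcal Y$ such that, for each $k$ and jointly with Theorem 1.3,*
$$(m_i^N,\nu_i^N)_{i\le k}\ \Longrightarrow\ \big(\Gamma_i^{-1/p}/\Sigma,\ \nu_i\big)_{i\le k}.$$
*The $\nu_i$ are i.i.d. with law $\Pi$, independent of $W$ and $(\Gamma_i)$. The distances between the modes of $\nu^N_1,\dots,\nu^N_k$ tend to infinity in probability. Moreover, there is a constant $s>0$ such that $N^{-1}\log|S_N|\to s/d$ in probability when $S_N$ is sampled from $\mu_N$.*

The limiting masses sum to one, and each $\nu_i$ is a probability at the lattice scale. Thus Theorem 1.4 describes the whole endpoint distribution. In the language of [5], the limit is a partitioned measure with infinitely many copies of $\mathbb Z^d$.

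**Remark 1.5.** The limiting masses have the Poisson–Dirichlet law $\mathrm{PD}(p,0)$, and the expected sum of their squares is $1-p$ [19]. Hence
$$\lim_{K\to\infty}\lim_{N\to\infty}\mathbb E\,\mu_N^{\otimes2}(|S_N-S_N'|\le K)=\frac\alpha{d+\alpha}.$$
In particular, the positive density in Theorem 1.2 cannot be improved to full density for these walks.

**Remark 1.6.** The question in [5] was posed for simple random walk, and we do not settle that case. Case (B) covers arbitrarily small perturbations of it having any prescribed finite number of moments. Our proof also does not cover the pure power law $b=0$, and we do not claim that $\kappa>4$ is optimal.

Both theorems rest on two results about fractional moments. Put $u_n=\mathbb EZ_n^p$. The first says that this moment is carried by exponentially rare environments.

**Proposition 1.7.** *There is $\sigma>0$ such that, for each $\gamma'\in(0,1)$, all large $n$ and all $R\le e^{3n^{\gamma'}}$,*
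$$\mathbb E\min\{(Z_n^R)^p,\ u_ne^{\sigma n}\}\le u_ne^{-\sigma n^{1-\gamma'}}.$$

A *profile* is a function $\varphi:\mathbb Z^d\to[0,\infty)$ with $V(\varphi):=\sum_x\varphi(x)^p\in(0,\infty)$. Let $f=\lim n^{-1}\log u_n$, and define
$$\varphi_n(y)=e^{-nf/p}\sum_x\varphi(x)Z_{0,n}(x,y).$$
For bounded Lipschitz $g:\mathcal Y\to\mathbb R$, put $G_g(\varphi)=\|\varphi\|^pg(\varphi/\|\varphi\|)$ and $G_g(0)=0$. Using $\min(1,t)\le t^p$, one obtains

$$|G_g(\varphi)-G_g(\psi)|\le C_g\|\varphi-\psi\|^p\le C_gV(|\varphi-\psi|).\tag{1.4}$$

**Proposition 1.8.** *There are a function $h$ with $cV\le h\le CV$, a probability $\Pi$ on $\mathcal Y$, and $s>0$ such that, for every profile $\varphi$, every such $g$ and every $\varepsilon>0$,*
$$\mathbb EG_g(\varphi_n)\to h(\varphi)\Pi(g),\qquad\mathbb E\big[\|\varphi_n\|^p;\ \big|\log\|\varphi_n\|^p-sn\big|>\varepsilon n\big]\to0.$$

### 1.3. Organization and strategy of the proof

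In Section 2 we tilt the environment by a fractional power of the partition function, and show that this tilt costs entropy linear in $n$. We use Jensen's inequality together with shifts of the environment, as in Junk [13]. For case (B) we adapt an idea of Junk and Lacoin [14]: a rare favorable stretch can be attached at many different times.

In Section 3 we prove that the endpoint profile is tight under the tilt, using a distinguished path as in the size-biasing of [6]. We then prove that it converges. The eigenfunction and equicontinuity argument follows the approach to products of random matrices in [12, 16].

In Section 4 we show that the polymer makes exactly one giant jump. A single long jump was used by Wei [20, Section 5] to reach exchangeable copies of the environment and bound the displacement from below. Here the jump reaches enough independent copies to find the rare environments of Section 2, and these contribute a Poisson process.

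We use $(\sum a_i)^p\le\sum a_i^p$ without comment. The positive constants $c,C$ may change from line to line.

## 2. Proof of Proposition 1.7

### 2.1. Preliminary results

**Lemma 2.1.** *(i) Let $U_i\ge0$ be identically distributed, and let $a_i\ge0$ be constants with finite sum $a$. Then $\mathbb Eg(\sum a_iU_i)\ge\mathbb Eg(aU_1)$ for every nonnegative concave $g$.*

*(ii) Force the steps at some given times to take given values, and give these steps weight one. The law of the resulting endpoint weights, up to a deterministic translation, does not depend on those values.*

*Proof.* Part (i) is Jensen's inequality. For (ii), changing the forced step at time $t$ amounts to translating all layers of the environment from time $t$ on. This preserves $\mathbb P$. ∎

By (i), $\mathbb EZ_n^\theta$ is supermultiplicative for $0<\theta\le1$, whatever the step law. In particular $f$ exists and $u_n\le e^{nf}$. Since $Z_n$ is the $q$-average of its forced versions, the lemma also gives, for distinct times $t_i$,

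$$\mathbb E\,Z_n[X_{t_1}=y_1,\dots,X_{t_j}=y_j]^p\le u_n\prod_{i\le j}q(y_i)^p.\tag{2.1}$$

We will combine this with the following consequence of (1.2):

$$\sum_{|y|>e^k}q(y)^p\le Ck^{1-\kappa},\qquad k\ge1.\tag{2.2}$$

For finitely supported $q_0$, let $Z^{(0)}_n$ be the partition function and put $f_0(\theta)=\sup_nn^{-1}\log\mathbb E(Z_n^{(0)})^\theta$ for $\theta\in[0,1]$. The supremum is also the limit, and $f_0$ is convex and lower semicontinuous.

**Lemma 2.2.** *If the $q_0$-polymer is in very strong disorder, then $f_0(p)>2f_0(p/2)$.*

*Proof.* In this proof $Z$ refers to $q_0$. Suppose that equality holds. Then $f_0$ is linear on $[0,p]$. Theorem 1.1 gives $f_0(\theta)\le\theta F+C\theta^2$ for small $\theta$, so the slope is less than $\lambda(\beta)=f_0(1)$. Multiply $\xi$ by a constant to make the slope zero. There is then $\theta_*\in[p,1)$ such that $f_0=0$ on $[0,\theta_*]$ and $f_0>0$ on $(\theta_*,1]$. We record three facts.

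First, $\sum_x\mathbb EZ_n(x)^\theta$ is submultiplicative and is at least $\mathbb EZ_n^\theta$. Hence
$$\sum_x\mathbb EZ_n(x)^\theta\ge1\qquad(0<\theta\le\theta_*).\tag{2.3}$$

Second,
$$\mathbb P(\exists\, n,x:\ Z_n(x)\ge e^a)\le e^{-\theta_*a}.\tag{2.4}$$
Indeed, let $P_T$ be the same probability with $n\le T$. Restarting at the first time and site of success gives
$$P_T^k\le\mathbb P\Big(\max_{n\le kT}Z_n\ge e^{ka}\Big)\le(kT+1)e^{-\theta_*ka}.$$
Let $k\to\infty$ and then $T\to\infty$.

Third, for each $\zeta>0$ there are $m$, $x_0$ and $a_0>0$ with
$$e^{-(\theta_*+\zeta)a_0}\le P_0:=\mathbb P(Z_m(x_0)\ge e^{a_0})\le e^{-\theta_*a_0}.$$
If the lower bound always failed, $\mathbb EZ_m(x)^\theta$ would be bounded in $m,x$ for some $\theta\in(\theta_*,1)$. Only polynomially many $x$ are reachable, so this would force $f_0(\theta)\le0$.

Take $T$ large, $j=\lceil(d+2)\log T/(\theta_*a_0)\rceil$ and $A=ja_0$. For a reachable site $v=(n,x)$ with $1\le n\le T$, define
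$$L_v=\{Z_n(x)\ge e^a\},\qquad H_v=\bigcap_{0\le i<j}\big\{Z_{n+im,\,n+(i+1)m}(x+ix_0,x+(i+1)x_0)\ge e^{a_0}\big\}.$$
Then $\mathbb P(H_v)=P_0^j\le T^{-d-2}$. Split the $O(T^{d+1})$ sites into $O(j^{d+1})$ classes, so that within a class the events $H_v$ depend on disjoint sets of variables.

Order one class by time, and let $E$ be the union of $L_v\cap H_v$ over it. The event $H_v$ is independent of $L_v$ and all the earlier events taken together. Decomposing at the first success,
$$\mathbb P(E)\ge P_0^j\sum_v\big(\mathbb P(L_v)-\mathbb P(E)\big)\ge P_0^j\sum_v\mathbb P(L_v)-\mathbb P(E).$$
By (2.4), $\mathbb P(E)\le e^{-\theta_*(a+A)}$. Summing over the classes gives, for every $a\in\mathbb R$,
$$\sum_{n\le T}\sum_x\mathbb P(Z_n(x)\ge e^a)\le C\min\{T^{d+1},\ j^{d+1}e^{\zeta A}e^{-\theta_*a}\}.$$
Integrate against $\theta e^{\theta a}\,da$ with $\theta<\theta_*$. By (2.3),
$$T\le C(\log T)^{d+1}\,T^{\zeta(d+2)/\theta_*+(d+1)(1-\theta/\theta_*)}.$$
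This is false for large $T$ if $\zeta$ and $\theta_*-\theta$ are small. ∎

### 2.2. End of the proof of Proposition 1.7

In case (A), choose $x$ with $q(x)>0$, and write $q=(1-\eta)q_0+\eta q_1$ with $q_0=\delta_x$ and $\eta=1-q(x)$. We can then treat both cases together. It suffices to take $R=e^{3n^{\gamma'}}$. Put $Z=Z_n^R$ and $\delta=n^{-\gamma'}$, and let $\theta\in[p(1-\delta),p]$.

Give each time $t$ a label $c_t$, which is either the symbol $\circ$ or a vector $y$ with $|y|\le R$. Put $w(\circ)=1-\eta$, $w(y)=\eta q_1(y)$ and $w(c)=\prod_tw(c_t)$. Let $Z^c$ be the partition function whose $t$-th step has law $q_0$ if $c_t=\circ$, and is forced to equal $c_t$ otherwise. Then
$$Z=\sum_cw(c)Z^c,$$
so $\mu(c)=w(c)Z^c/Z$ is a probability on label sequences.

Set $\ell(\theta)=\log\mathbb EZ^\theta$ and $\ell_0(\theta)=\log\mathbb E(Z_n^{(0)})^\theta$. Under $\mathbb Q$, let the environment have density $Z^\theta/\mathbb EZ^\theta$, and let $c$ be sampled from $\mu$. The relative entropy of this environment with respect to $\mathbb P$ is
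$$H=\theta\ell'(\theta)-\ell(\theta).$$

We first bound the law of the labels. Since $ab^{\theta-1}\le a^\theta$ for $0\le a\le b$, Lemma 2.1 gives
$$\mathbb Q(c_t=y)\le\frac{\mathbb EZ[c_t=y]^\theta}{\mathbb EZ[c_t=\circ]^\theta}\le\Big(\frac{\eta\,q_1(y)}{1-\eta}\Big)^\theta.$$
For large $n$ we have $(2+R)^{d\delta}\le e^{4d}$ and $b\theta\ge3$. Hence $\sum_{|y|\le R}q_1(y)^\theta\log(2+|y|)\le C(q_1)$.

Let $\bar w(\circ)=1-\eta$ and $\bar w(y)=\eta c_d(2+|y|)^{-d-1}$, where $c_d$ makes $\bar w$ a probability on $\{\circ\}\cup\mathbb Z^d$. For large $n$, the preceding bounds give
$$\mathbb E_{\mathbb Q}\log\frac1{\bar w(c_t)}\le K:=\log\frac1{1-\eta}+C(q_1)\Big(\frac\eta{1-\eta}\Big)^p\Big(1+\log\frac1\eta\Big).$$

Now test the entropy against $M=\sum_c\bar w(c)(Z^c)^{\theta/2}$. Lemma 2.1 gives $\log\mathbb EM\le\ell_0(\theta/2)$. Since $\sum_cw(c)\le1$, we have $\sum_c\mu(c)\log(\mu(c)/w(c))\ge0$, that is, $\sum_c\mu(c)\log Z^c\ge\log Z$. Bounding $M$ below by each of its terms and averaging over $\mu$,
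$$\log M\ge\sum_c\mu(c)\log\bar w(c)+\tfrac\theta2\log Z.$$
The entropy inequality $H\ge\mathbb E_{\mathbb Q}\log M-\log\mathbb EM$ therefore yields
$$H\ge-nK+\tfrac12\big(H+\ell(\theta)\big)-\ell_0(\theta/2).$$
Also $Z\ge(1-\eta)^nZ_n^{(0)}$, so $\ell(\theta)\ge\ell_0(\theta)-nK$. The convex functions $\ell_0/n$ converge locally uniformly on $(0,1)$. Thus, uniformly in our range of $\theta$,

$$H/n\ge f_0(p)-2f_0(p/2)-3K-o(1).\tag{2.5}$$

In case (B), the right side has a positive limit by Lemma 2.2, because $K\to0$ as $\eta\to0$.

In case (A), $K$ does not depend on $\beta$, and $f_0(\theta)=\lambda(\theta\beta)$. For any fixed $x$, as $t\to\infty$,
$$(\mathbb Ee^{t\omega})^2\sim\mathbb E[e^{t\omega};\omega>x]^2\le\mathbb P(\omega>x)\,\mathbb Ee^{2t\omega}.$$
So $\lambda(2t)-2\lambda(t)\to\infty$, and the limit in (2.5) is positive for large $\beta$.

In both cases $H\ge2\sigma n$ for large $n$, with $\sigma>0$ independent of $\gamma'$. Integrate $(\ell(\theta)/\theta)'=H/\theta^2$ over $[p(1-\delta),p]$. For $U=Z^p/u_n$, this gives $\mathbb EU^{1-\delta}\le e^{-2\sigma n\delta}$. The proposition follows from $\min(U,e^{\sigma n})\le U^{1-\delta}e^{\sigma n\delta}$. ∎

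## 3. Proof of Proposition 1.8

For the rest of the paper, multiply $\xi$ by $e^{-f/p}$, so that $f=0$. Put $v_n(\varphi)=\mathbb EV(\varphi_n)$ and $v_n=v_n(\delta_0)$. The sequence $v_n$ is finite, submultiplicative and at least $u_n$. Therefore $u_n\le1\le v_n$. Moreover,

$$c\,u_nV(\varphi)\le v_n(\varphi)\le v_nV(\varphi).\tag{3.1}$$

The upper bound is subadditivity. For the lower bound, put $k(z)=Z_{0,n}(-z,0)$. Then $\varphi_n(y)$ has the law of $\sum_zk(z)\varphi(y-z)$, and Jensen's inequality gives $v_n(\varphi)\ge V(\varphi)\mathbb E\|k\|^p$. By time reversal, $\mathbb E\|k\|^p=u_{n-1}\mathbb E\xi^p$. Finally $u_n\le(\mathbb E\xi)^pu_{n-1}$.

### 3.1. Tightness under the tilt

Given $\varphi$ and $n$, define a probability on environments and paths $S=(S_0,\dots,S_n)$ by
$$\mathbb Q_n(d\omega,S)=\frac{\varphi_n(S_n)^{p-1}}{v_n(\varphi)}\,\varphi(S_0)\prod_{t=1}^nq(X_t)\xi_{t,S_t}\ \mathbb P(d\omega).$$
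We call $S$ the *spine*. The pair $(\omega,S_n=x)$ has density $\varphi_n(x)^p/v_n(\varphi)$. If $A$ is a set of paths, possibly depending on $\omega$, then

$$\mathbb Q_n(A)\le\mathbb EV(\varphi_n[A])/v_n(\varphi),\tag{3.2}$$

again because $ab^{p-1}\le a^p$ for $a\le b$.

**Lemma 3.1.** *Let $\varphi$ be allowed to depend on $n$, and suppose that $e^{-\sigma n/2}V(\varphi)/\varphi(S_0)^p\to0$ in $\mathbb Q_n$-probability. Then the profiles $\varphi_n(S_n+\cdot)/\varphi_n(S_n)$ are tight in $\ell^p$ under $\mathbb Q_n$.*

*Proof.* As in (2.1), Lemma 2.1 gives $\mathbb EV(\varphi_n[X_t=y])\le q(y)^pv_n(\varphi)$. Hence $\mathbb Q_n(X_t=y)\le q(y)^p$.

Put $R_m=e^{m^{1/3}}$. By (2.2) and $\kappa>4$, paths with a step longer than $R_m$ contribute $o(v_m)$ to $v_m$. The other paths have $O((mR_m)^d)$ endpoints. Thus

$$v_m\le C(mR_m)^du_m=e^{o(m)}u_m.\tag{3.3}$$

*Step 1: the end of the spine is heavy.* The probability that, for some $m\in[m_0,n]$, one of the last $m$ steps is longer than $R_m$ is at most
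$$Cm_0^{1+(1-\kappa)/3}+C\sum_{m>m_0}m^{(1-\kappa)/3}.$$
This tends to zero as $m_0\to\infty$.

Let $B_m=Z_{n-m,n}(S_{n-m},S_n)$. Apply (3.2) and split paths at time $n-m$. By (3.1), $v_n(\varphi)\ge cu_mv_{n-m}(\varphi)$. Proposition 1.7 then gives, for large $m$,
$$\begin{aligned}&\mathbb Q_n\big(\text{the last $m$ steps are at most }R_m,\ B_m^p\le u_me^{\sigma m}\big)\\&\qquad\le\frac C{u_m}\sum_x\mathbb E\min\{Z_m^{R_m}(x)^p,u_me^{\sigma m}\}\le C(mR_m)^de^{-\sigma m^{2/3}}.\end{aligned}$$
This is summable. Hence, with probability tending to one as $m_0\to\infty$, uniformly in $n$ and $\varphi$,

$$B_m^p>u_me^{\sigma m}\qquad\text{for all }m_0\le m\le n.\tag{3.4}$$

In the same way, $\mathbb Q_n(B_m\le\varepsilon)\le Cu_m^{-1}\sum_x\mathbb E\min\{Z_m(x),\varepsilon\}^p$. So $1/B_m$ is tight for each fixed $m$.

*Step 2: the other paths are light.* Let $D_m(y)$ be the weight of the paths from $(n-m,S_{n-m})$ to $(n,y)$ that avoid the spine after time $n-m$. Let $D_*(y)$ be the contribution to $\varphi_n(y)$ of the paths that never meet the spine. Decompose paths at their last visit to the spine. Since $\varphi_n(S_n)\ge\varphi_{n-m}(S_{n-m})B_m$,

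$$\frac{\varphi_n}{\varphi_n(S_n)}\le\frac{D_*}{\varphi(S_0)B_n}+\sum_{m=0}^n\frac{D_m}{B_m}.\tag{3.5}$$

Condition on the spine and the weights on it. The remaining weights have a density proportional to $\varphi_n(S_n)^{p-1}$ with respect to their product law. This density is bounded and decreasing, while $D_m$ and $D_*$ are increasing functions of these weights alone. The Harris inequality gives
$$\mathbb E_{\mathbb Q_n}D_m(S_{n-m}+y)^p\le\mathbb EZ_m(y)^p,\qquad\mathbb E_{\mathbb Q_n}V(D_*)\le v_nV(\varphi).$$

By (3.3), (3.4) and the hypothesis, the first term of (3.5) tends to zero in $\ell^p$ in probability. On the event (3.4), the terms with $m\ge m_0$ have total $V$-mass of expectation at most $\sum_{m\ge m_0}e^{-\sigma m}v_m/u_m$, which is small for large $m_0$. Each of the finitely many other terms is tight in $\ell^p$ after centering at $S_n$, because $1/B_m$ and $S_n-S_{n-m}$ are tight. So the $V$-mass of (3.5) is bounded in probability and its tails are uniformly small. ∎

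Let $x^*$ be a maximizer of $\varphi_n$. The rescaled profile is at least one at $x^*-S_n$. So under the hypothesis of the lemma,

$$\mathbb E\sum_{|x-x^*|>K}\varphi_n(x)^p=v_n(\varphi)\,\mathbb Q_n(|S_n-x^*|>K)\le\varepsilon_Kv_n(\varphi),\qquad\varepsilon_K\to0.\tag{3.6}$$

Apply the lemma to $\delta_0$. For some $C$, the event $\{V(\varphi_n)\le C\|\varphi_n\|^p\}$ has $\mathbb Q_n$-probability at least $1/2$, and therefore $v_n\le2Cu_n$. With (3.1), we obtain

$$c\le u_n\le1\le v_n\le C,\qquad cV(\varphi)\le v_n(\varphi)\le CV(\varphi).\tag{3.7}$$

Now (3.2) gives $\mathbb Q_n(S_0=x)\le C\varphi(x)^p/V(\varphi)$. Hence the lemma applies to every fixed profile.

### 3.2. End of the proof of Proposition 1.8

Give profiles the metric $V(|\varphi-\psi|)$. By linearity and (3.7),

$$\mathbb EV(|\varphi_n-\psi_n|)\le CV(|\varphi-\psi|)\qquad\text{for all }n.\tag{3.8}$$

*An eigenfunction.* The functions $n^{-1}\sum_{k<n}v_k(\cdot)$ are uniformly Lipschitz on a separable space. A subsequence therefore converges pointwise to a Lipschitz function $h$. It is translation invariant and homogeneous of degree $p$, and $cV\le h\le CV$. Dominated convergence gives $\mathbb Eh(\varphi_1)=h(\varphi)$.

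Let $\mathbb P^\varphi$ have density $h(\varphi_n)/h(\varphi)$ on the first $n$ layers, for every $n$. Let $\mathcal X$ be the Polish space of profiles with $V=1$, modulo translations. Write $[\varphi]\in\mathcal X$ for the class of the normalized profile. Under $\mathbb P^\varphi$, the sequence $[\varphi_n]$ is a Markov chain with the following properties.

1. It is Feller, by (3.8).
2. Its laws are tight from every starting point, by Lemma 3.1 and $h\asymp V$.
3. For every open neighborhood $B$ of $[\delta_0]$, the probability of entering $B$ in one step is bounded away from zero on compact sets.

For the third property, note that one sufficiently large weight at a reachable site puts $[\varphi_1]$ in $B$. So the probability is positive by (1.1). It is lower semicontinuous in the starting point by the Feller property.

*Convergence.* The first two properties give an invariant probability $\pi$, as a limit point of Cesàro averages. By (1.4) and (3.8), the functions
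$$J_n([\varphi])=\mathbb E^\varphi\big[(G_g/h)(\varphi_n)\big]=\mathbb EG_g(\varphi_n)/h(\varphi)$$
are uniformly bounded and equicontinuous.

Run two independent chains from $x,x'\in\mathcal X$. By tightness, with probability arbitrarily close to one, they lie simultaneously in a fixed compact set infinitely often. By the third property and the conditional Borel–Cantelli lemma, the first time $T$ at which both lie in $B$ is almost surely finite. The strong Markov property gives
$$|J_n(x)-J_n(x')|\le\sup_k\operatorname{osc}_BJ_k+C\Pr(T>n).$$
Shrinking $B$ shows that $J_n(x)-J_n(x')\to0$. Integrating in $x'$ against $\pi$ gives $J_n(x)\to\pi(G_g/h)$.

Multiply $h$ by a constant so that $(\|\cdot\|^p/h)\,\pi$ is a probability, and let $\Pi$ be its image in $\mathcal Y$. This proves the first assertion.

The map $\mathcal X\to\mathcal Y$ is a continuous injection between Polish spaces. Hence the functions $G_g/h$ determine probabilities on $\mathcal X$. With tightness, it follows that $[\varphi_n]$ converges in law to $\pi$ from every starting point.

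*The growth rate.* Put $\varrho_t=h(\varphi_t)/h(\varphi_{t-1})$. It is at most $C$ times a convex combination of the $\xi_{t,y}^p$, with coefficients determined by the earlier layers. Thus, under $\mathbb P^\varphi$, the variables $\log\varrho_t$ have bounded conditional second moments. Their conditional mean is $\chi([\varphi_{t-1}])$, where
$$\chi([\varphi])=\mathbb E[\varrho_1\log\varrho_1].$$
The function $\chi$ is bounded and continuous. It is strictly positive because $\varrho_1$ is nonconstant with mean one. Put $s=\pi(\chi)>0$.

Let $P$ be the transition operator of the chain. For fixed $k$, a martingale second moment bound shows that $n^{-1}\sum_{t\le n}\log\varrho_t$ and $n^{-1}\sum_{t<n}P^k\chi([\varphi_t])$ differ by $o(1)$ in $L^1$. Hence
$$\limsup_n\mathbb E^\varphi\big|n^{-1}\log h(\varphi_n)-s\big|\le\pi(|P^k\chi-s|),$$
and the right side vanishes as $k\to\infty$. The ratio $h(\varphi_n)/\|\varphi_n\|^p$ is tight and bounded below, so the second assertion follows. ∎

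## 4. Proof of Theorems 1.3 and 1.4

We keep the normalization $f=0$ and use the scales (1.3). Decreasing $\sigma$, we may assume that $\sigma<s$. For $1\le\tau\le N$, put
$$Y_{\tau,z}=\xi_{\tau,z}Z_{\tau,N}(z,\cdot).$$
By (2.1) and (2.2),

$$\mathbb E\|Y_{\tau,z}\|^p\le C,\qquad\mathbb E\|Y_{\tau,z}-Y^r_{\tau,z}\|^p\le CN^{1+\gamma(1-\kappa)}\to0.\tag{4.1}$$

### 4.1. Sources spread over a cube

Let $a=(a_\tau)_{\tau\ge1}$ be a deterministic nonnegative sequence with $\sum a_\tau^p<\infty$. For $D\subset\mathbb Z^d$, define
$$\Phi^a_D=\sum_{\tau\le N}a_\tau\sum_{z\in D}Y_{\tau,z}.$$
To detect atypical sizes, we use the test function
$$G_{N,\varepsilon}(\varphi)=\min\{\|\varphi\|^p,e^{(s-\varepsilon)N}\}+\big(\|\varphi\|^p-e^{(s+\varepsilon)N}\big)_+.$$
It satisfies (1.4) with constant one. For large $N$, it is at least $\|\varphi\|^p/2$ whenever $\big|\log\|\varphi\|^p-sN\big|>2\varepsilon N$.

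**Lemma 4.1.** *There is a function $w(a)$, continuous in $a\in\ell^p$ and positive when $a_1>0$, such that for $\Lambda=\Lambda_0$,*
$$\rho^{-d}\,\mathbb EG_g(\Phi^a_\Lambda)\to w(a)\Pi(g),\qquad\rho^{-d}\,\mathbb EG_{N,\varepsilon}(\Phi^a_\Lambda)\to0.$$

*Proof.* We have $\mathbb E\|\Phi_\Lambda^a-\Phi_\Lambda^{a'}\|^p\le C\rho^d\sum|a_\tau-a'_\tau|^p$. This gives continuity of the limit and allows us to assume that $a_\tau=0$ for $\tau\ge k$.

Let $\Psi_z=\sum_{\tau<k}a_\tau\xi_{\tau,z}Z_{\tau,k-1}(z,\cdot)$ and $\psi_z=\Psi_z*q$. Then
$$\Phi_D^a=\sum_{z\in D}\sum_x\psi_z(x)Y_{k,x}.$$
The function $j(x)=\mathbb E\psi_0(x)^p$ is summable, and the $\psi_z$ are independent of the $Y_{k,x}$.

Put $A(x)=\|Y_{k,x}\|$ and $A'(x)=\sum_yY_{k,x}(y)\,q(\Lambda-y)$. Since $Nr=o(\rho)$, (4.1) gives $\sum_{x\in\Lambda}\mathbb E(A(x)-A'(x))^p=o(\rho^d)$.

After reversing time and reflecting space, $A'$ is the evolution of $\mathbf 1_{-\Lambda}$ over $N-k+1$ steps. Lemma 3.1 applies to this initial profile because $\rho^d=e^{o(N)}$. Let $x^*$ maximize $A'$. By (3.6) and (3.7),

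$$\sum_{x\in\Lambda}\mathbb E[A(x)^p;\ |x-x^*|>K]\le(C\varepsilon_K+o(1))\rho^d.\tag{4.2}$$

Tile $\mathbb Z^d$ with cubes of fixed side $L$, and let $D^*$ be the tile containing $x^*$. We keep only the tiles $D\subset\Lambda$, at a cost of $o(\rho^d)$. If $G$ is $G_g$ or $G_{N,\varepsilon}$, then
$$\Big|G\Big(\sum_D\Phi^a_D\Big)-\sum_DG(\Phi^a_D)\Big|\le C\sum_{D\ne D^*}\|\Phi^a_D\|^p\le C\sum_{D\ne D^*}\sum_{z\in D}\sum_x\psi_z(x)^pA(x)^p.$$

Take expectations. The terms with $|x-z|>K$ contribute at most $C\rho^d\sum_{|x|>K}j(x)$. Those with $z$ within $2K$ of the complement of its tile contribute at most $C\rho^dK/L$. In all the other terms, $x\in\Lambda$ and $|x-x^*|>K$, so (4.2) applies. Taking $K=\sqrt L$ gives

$$\limsup_{N\to\infty}\big|\rho^{-d}\mathbb EG(\Phi^a_\Lambda)-L^{-d}\mathbb EG(\Phi^a_D)\big|\longrightarrow0\qquad(L\to\infty).\tag{4.3}$$

For fixed $L$, condition on $\Psi_D=\sum_{z\in D}\Psi_z$ and apply Proposition 1.8. Dominated convergence gives
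$$\mathbb EG_g(\Phi_D^a)\to\mathbb Eh(\Psi_D)\,\Pi(g),\qquad\mathbb EG_{N,\varepsilon}(\Phi_D^a)\to0.$$
By (4.3) with $g=1$, the limit $w(a)=\lim_LL^{-d}\mathbb Eh(\Psi_D)$ exists, and both assertions follow. Finally, $w$ is increasing in $a$, and $h\ge cV$ gives $w(a_1,0,0,\dots)\ge ca_1^p$. ∎

### 4.2. Reduction to one giant jump

Call $v\in\rho\mathbb Z^d$ *far* if $|v|>N\rho$. By (1.2), $\sum_{v\text{ far}}q(v)^p\le C\rho^{-d}$. Let $\Lambda_v^\circ$ consist of the points at distance more than $2Nr$ from the complement of $\Lambda_v$. For far $v$, define
$$\Phi_v=\sum_{\tau\le N}Z^r_{\tau-1}\sum_{z\in\Lambda_v^\circ}Y^r_{\tau,z},\qquad\widetilde\Phi_v=\Phi_v\,\mathbf 1\{\|\Phi_v\|^p>e^{\sigma N}\}.$$
The support of $\Phi_v$ lies in $\Lambda_v$, at distance more than $Nr$ from its complement.

**Lemma 4.2.** *We have*
$$Z_N(\cdot)=(1+o(1))\sum_{v\text{ far}}q(v)\widetilde\Phi_v+\mathcal E_N,$$
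*where the $o(1)$ is uniform in the site and the environment, and $N^b\|\mathcal E_N\|\to0$ in probability.*

*Proof.* A contribution can be put into $\mathcal E_N$ if the $p$-th power of its mass is $o(N^{-\kappa})$ in probability.

The weight of the paths with at least two steps longer than $r$ has $p$-th moment at most $CN^{2+2\gamma(1-\kappa)}$, by (2.1) and (2.2). This is $o(N^{-\kappa})$ by (1.3). The paths with all steps at most $2N\rho$ are negligible by Proposition 1.7, since $2N\rho\le e^{3N^\gamma}$ for large $N$.

Every remaining path has exactly one step longer than $r$, and that step lands in a far cube. Consider all paths with this property. If the long step goes from $x$ to $z\in\Lambda_v$, then $|x|\le Nr$, so $q(z-x)=(1+o(1))q(v)$ uniformly. The paths with $z\in\Lambda_v^\circ$ therefore contribute $(1+o(1))q(v)\Phi_v$. The total weight of those landing in the boundary layers has $p$-th moment at most $CN^2r/\rho$, which is negligible.

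It remains to replace $\Phi_v$ by $\widetilde\Phi_v$. Split $Z_N^r$ at its $\tau$-th step, and apply Lemma 2.1(i) conditionally on the layers before $\tau$. With Proposition 1.7 and (3.7), this gives
$$\mathbb E\min\{(Z^r_{\tau-1}\|Y^r_{\tau,z}\|)^p,e^{\sigma N}\}\le C\,\mathbb E\min\{(Z_N^r)^p,e^{\sigma N}\}\le Ce^{-\sigma N^{1-\gamma}}.$$
The function $t\mapsto\min(t^p,e^{\sigma N})$ is subadditive. Hence
$$\mathbb E\Big\|\sum_{v\text{ far}}q(v)(\Phi_v-\widetilde\Phi_v)\Big\|^p\le CNe^{-\sigma N^{1-\gamma}}.\qquad∎$$

### 4.3. End of the proof of Theorems 1.3 and 1.4

*The random shift.* By (2.1), (2.2) and Proposition 1.7,
$$\mathbb E\min(Z_n^p,1)\le Cn^{1+\gamma(1-\kappa)}+Ce^{-\sigma n^{1-\gamma}}.$$
This is summable, since (1.3) implies $\gamma(\kappa-1)>3$. So the sequence $a_\tau=Z_{\tau-1}$ belongs to $\ell^p$ almost surely, and $a_1=1$. Let $c_1$ be $c_q^pd^\kappa$ times the volume of the unit ball, and define
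$$W=c_1s^{-\kappa}\,w(Z_0,Z_1,Z_2,\dots)\in(0,\infty).$$

Let $\mathcal G_N$ be generated by the $\omega_{t,x}$ with $t\le N$ and $|x|\le Nr$. Write $\mathbb E_N$ for conditional expectation given $\mathcal G_N$. The coefficients $Z^r_{\tau-1}$ are $\mathcal G_N$-measurable, and the other factors of $\Phi_v$ depend only on the environment in $\Lambda_v$. Thus the profiles $\Phi_v(v+\cdot)$, for far $v$, are conditionally i.i.d. Let $\Phi$ denote one of them.

We have $Z^r_{\tau-1}\uparrow a_\tau$ as $N\to\infty$. Regard the coefficients as fixed and the environment in the cube as independent of them. By (4.1), removing the truncation and restoring the boundary layer changes $\Phi$ by a function whose mass has $p$-th moment $o(\rho^d)$. The same holds for replacing the coefficients by $a$. Lemma 4.1 therefore gives, almost surely,

$$\begin{gathered}\rho^{-d}\,\mathbb E_NG_g(\Phi)\to w(a)\Pi(g),\\ \rho^{-d}\,\mathbb E_N\big[\|\Phi\|^p;\ \big|\log\|\Phi\|^p-sN\big|>\varepsilon N\big]\to0.\end{gathered}\tag{4.4}$$

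*The Poisson limit.* Counting lattice points with (1.2), we have, uniformly in $t\ge e^{\sigma N/2}$,

$$n_N(t):=\#\{v\text{ far}:\ q(v)^pt>1\}=(1+o(1))\,c_1\rho^{-d}\,t\,(\log t)^{-\kappa}.\tag{4.5}$$

Here the relevant radius is exponential in $N$, so it is much larger than $N\rho$.

For far $v$ with $\widetilde\Phi_v\ne0$, put $\zeta_v=N^bq(v)\|\Phi_v\|$, and let $\nu_v\in\mathcal Y$ be the class of $\Phi_v/\|\Phi_v\|$. For fixed $x>0$,
$$\sum_v\mathbb E_N[g(\nu_v);\ \zeta_v>x]=\mathbb E_N\Big[g\big(\Phi/\|\Phi\|\big)\,n_N\big(N^\kappa x^{-p}\|\Phi\|^p\big);\ \|\Phi\|^p>e^{\sigma N}\Big].$$
On the event in this expectation, the count is at most $C\rho^{-d}x^{-p}\|\Phi\|^p$. When $\log\|\Phi\|^p=(s+o(1))N$, it equals $(1+o(1))c_1s^{-\kappa}\rho^{-d}x^{-p}\|\Phi\|^p$. So (4.4) yields, almost surely,

$$\sum_v\mathbb E_N[g(\nu_v);\ \zeta_v>x]\longrightarrow Wx^{-p}\,\Pi(g).\tag{4.6}$$

Each cube contributes a point with conditional probability at most $C\rho^de^{-\sigma N}\sum a_\tau^p$, which tends to zero. We apply the Poisson limit theorem for null arrays [15]: if independent points are each present with uniformly small probability, and their total intensity converges weakly to a finite measure, then they converge to the Poisson process with that intensity.

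Apply this on $\{\zeta>x\}$ for each $x>0$. Conditionally on $\mathcal G_N$, the points $(\zeta_v,\nu_v)$ converge to a Poisson process of intensity $Wpx^{-p-1}dx\otimes\Pi$. This process can be written as $(W^{1/p}\Gamma_i^{-1/p},\nu_i)_{i\ge1}$.

The upper bound on the count is uniform in $x\le1$. Integrating it gives
$$\mathbb E_N\sum_v\zeta_v\mathbf 1\{\zeta_v\le x\}\le Cx^{1-p}\sum_\tau a_\tau^p.$$
Small points thus contribute negligibly, and the sum $\sum_v\zeta_v$ converges to $W^{1/p}\Sigma$ jointly with the largest points and their marks.

*Conclusion.* By Lemma 4.2, $N^bZ_N\Rightarrow W^{1/p}\Sigma$. Undoing the normalization of $\xi$ shows that $F=f/p$ and proves Theorem 1.3.

The limiting points are distinct, and the error in Lemma 4.2 is $o(Z_N)$ in $\ell^1$, in probability. Hence the $k$ heaviest cubes are, with probability tending to one, those with the $k$ largest values of $\zeta_v$. Their masses and conditional laws converge as stated in Theorem 1.4. Their modes lie, with probability tending to one, in the supports of the corresponding $\Phi_v$, which are more than $Nr$ apart.

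Finally, by (4.4) and (4.5), the largest points come from cubes with $\|\Phi_v\|^p=e^{(s+o(1))N}$. Since $\zeta_v$ is of order one for these cubes, $q(v)^p=e^{-(s+o(1))N}$, and so $|v|=e^{(s/d+o(1))N}$. This completes the proof of Theorem 1.4. ∎
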